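\documentclass[10pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}

\title[ ]{A logarithmic threshold for the absolutely continuous spectrum of perturbed quasi-periodic Schr\"odinger operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Sac}{\Sigma_{\mathrm{ac}}}

\begin{document}

\begin{abstract}
For every irrational frequency, we show that the absolutely continuous spectrum of an analytic quasi-periodic Schr\"odinger operator survives all square summable perturbations, and all perturbations of square summable variation which are $O((\ln|n|)^{-s})$ with $s>1$. The almost Mathieu operator shows that the condition $s>1$ is sharp.
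\end{abstract}

\maketitle

\section{Introduction and main results}

A bounded real sequence $U$ defines a Schr\"odinger operator on $\ell^2(\Z)$ by
\begin{equation*}
(H_U\phi)_n=\phi_{n+1}+\phi_{n-1}+U_n\phi_n .
\end{equation*}
This paper is about potentials of the form
\begin{equation}\label{qp}
U=V+W,\qquad V_n=f(\theta+n\alpha),
\end{equation}
where $f$ is real analytic on $\T=\R/\Z$, the frequency $\alpha$ is irrational, the phase $\theta$ is arbitrary, and $W_n\to0$ as $|n|\to\infty$. We call $V$ the background. For $f(x)=2\lambda\cos 2\pi x$, the operator $H_V$ is the almost Mathieu operator (AMO), and we write $\Sigma_{\lambda,\alpha}$ for its spectrum.

Let $\Sac^{+}(U)$ and $\Sac^-(U)$ be the essential supports of the absolutely continuous (a.c.) spectrum of $H_U$ restricted to a right and a left half-line. These sets are defined up to Lebesgue null sets and do not depend on the endpoint of the half-line. Together they determine the a.c.\ part of $H_U$ up to unitary equivalence. The problem is to decide how slowly $W$ may decay without changing them. By trace class scattering theory, $W\in\ell^1$ never changes them. There are two classical ways to go beyond $\ell^1$.

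The first is to assume only a bound on the size of $W$. Deift and Killip \cite{DK} proved that $W\in\ell^2$ preserves the a.c.\ spectrum of the free operator. This was extended to periodic backgrounds in \cite{Killip,DKS} and to finite gap backgrounds in \cite{Yud}. Kiselev, Last and Simon \cite[Remark after Theorem 1.6]{KLS} conjectured that the same is true for every background. Christ and Kiselev \cite{CK} gave conditional criteria for power decaying $W$, and Breuer and Last \cite{BL} treated random $W$.

The second is to let $W$ vary slowly. Weidmann's theorem \cite{Wei} says that a decaying $W$ of bounded variation preserves the free a.c.\ spectrum. Last \cite{Last} conjectured that square summable variation is enough, and Denisov \cite{Den} proved this. Breuer, Last and Simon \cite{BLS} formulated the conjecture for periodic backgrounds, and Kaluzhny and Shamis \cite{KS} proved it for decaying perturbations. None of these results needs a rate of decay. On the other hand, Last \cite{Last} showed that Weidmann's theorem fails for some backgrounds.

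The methods for periodic and finite gap backgrounds use the band structure of the spectrum, whereas the spectrum of AMO is a Cantor set. For quasi-periodic backgrounds, the closest earlier work is by Damanik, Li, You and Zhou \cite{DLYZ}. They recall the $\ell^2$ conjecture, and prove that in the almost reducible regime the essential spectrum stays purely a.c.\ if $\sum|nW_n|<\infty$.

We solve both problems for all backgrounds of the form \eqref{qp}, with no condition on the frequency or on the size of $f$. For a function $g$ on $\T$, put $\|g\|_h=\sum_k|\widehat g_k|e^{h|k|}$. Let $Z$ be the set of real energies at which the Lyapunov exponent of the background vanishes.

\begin{thm}\label{main}
Let $V$ be given by \eqref{qp}, and let
\begin{equation*}
W_n=w_n+g_n(\theta+n\alpha),
\end{equation*}
where $w\in\ell^2(\Z)$ is real and the $g_n$ are real valued functions on $\T$. Suppose that for some $h>0$ and $0<\kappa<1$ the norms $\|g_n\|_h$ are finite and
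\begin{equation}\label{hyp}
\sum_n\|g_{n}-g_{n-1}\|_h^2<\infty,\qquad \sum_n\exp\left(-\|g_n\|_h^{-\kappa}\right)<\infty .
\end{equation}
Then $\Sac^{\pm}(V+W)=\Sac^\pm(V)=Z$. In particular, the a.c.\ parts of $H_{V+W}$ and $H_V$ are unitarily equivalent.
\end{thm}

Terms with $g_n=0$ count as zero in the second sum. If the $g_n$ are constant functions, we get the following statement.

\begin{thm}\label{main1}
Let $V$ be given by \eqref{qp}. Then $\Sac^{\pm}(V+W)=\Sac^\pm(V)$ in each of the following cases:
\begin{enumerate}
\item[(i)] $W\in\ell^2$;
\item[(ii)] $\sum|W_n-W_{n-1}|^2<\infty$ and $W\in\ell^p$ for some $p<\infty$;
\item[(iii)] $\sum|W_n-W_{n-1}|^2<\infty$ and $W_n=O((\ln|n|)^{-s})$ for some $s>1$.
\end{enumerate}
\end{thm}

Unlike in the periodic case, a rate of decay is necessary, and the one in (iii) is the right one. Recall that $\alpha$ is Diophantine if $\|k\alpha\|_\T\geq c|k|^{-C}$ for some $c,C>0$ and all $k\neq0$, where $\|x\|_\T=\mathrm{dist}(x,\Z)$.

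\begin{thm}\label{main2}
Let $H_V$ be the AMO with $0<\lambda<1$ and Diophantine $\alpha$. Let
\begin{equation*}
W_n=\frac{\mu}{(\ln(|n|+2))^{s}},\qquad \mu\in\R\setminus\{0\},\quad s>0 .
\end{equation*}
If $s>1$, then $\Sac^\pm(V+W)=\Sigma_{\lambda,\alpha}$. If $s\leq1$, then $H_{V+W}$ has no a.c.\ spectrum.
\end{thm}

\begin{rem}
(1) Theorem \ref{main1}(i) is the Kiselev--Last--Simon conjecture for analytic one-frequency backgrounds. The terms $g_n(\theta+n\alpha)$ are the quasi-periodic counterpart of the slowly varying periodic sequences of \cite{BLS,KS}. For example, they allow the coupling and the phase of AMO to drift towards limits.

(2) Theorem \ref{main} is false for $\kappa=1$. Indeed, take $s=1$ and $0<\mu<1$ in Theorem \ref{main2}.

(3) Our results concern the a.c.\ part only. We do not exclude singular spectrum inside $Z$.
\end{rem}

The logarithm comes from the size of the spectral gaps, as the following heuristic shows. Near the site $n$, a slowly varying $W$ shifts the energy from $E$ to $E-W_n$, so a wave has to cross infinitely many gaps on its way to infinity. Gaps within distance $\sigma$ of a typical $E$ have labels at least of order $1/\sigma$, so their length should be at most about $e^{-c/\sigma}$. They are harmless if $|W_n|$ is of order $\sigma$ at far fewer than $e^{c/\sigma}$ sites.

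Our starting point is the method by which Liu and Shi \cite{LS} proved exponential upper bounds on gaps for Liouville frequencies, following Moser and P\"oschel \cite{MP} and Leguil, You, Zhao and Zhou \cite{LYZZ}. One conjugates the cocycle to a normal form at a single energy $E$, applies the same conjugacy at $E+\epsilon$, and averages out the error. In \cite{LS}, $E$ is a gap edge and two averaging steps suffice. For very Liouville frequencies the spectrum has exceptional energies near which it is not homogeneous \cite{ALSZ}. We therefore start from a typical energy, where Avila, Fayad and Krikorian \cite{AFK} provide the normal form. The perturbation $g_n$ takes the place of $\epsilon$, and we average until the error is almost exponentially small in $1/\epsilon$. To avoid the small divisors of $\alpha$, we iterate the cocycle $q_j$ times, where $q_j$ is a continued fraction denominator. This device is from \cite{FK,AFK}.

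We then compare the Weyl function of $H_{V+W}$ with that of the background at the shifted parameter, in the hyperbolic metric. This metric was used to find a.c.\ spectrum in \cite{FHS}, and the idea of working in the upper half-plane is common to \cite{DK,Killip,Den,KS}. Here the distance is bounded by the real part of one analytic function, and Plessner's theorem finishes the proof. No interval of spectrum is needed. The negative part of Theorem \ref{main2} uses gaps as barriers, in the manner of \cite{SS,LaS}.

Section 2 fixes the notation. Section 3 carries out the averaging, except for a linear lemma which is proved in the Appendix. Section 4 contains the comparison of Weyl functions, and Section 5 the proofs of Theorems \ref{main}, \ref{main1} and \ref{main2}.

\section{Basic concepts and notations}

\subsection{Function spaces and continued fractions}
Let $\A_h$ be the complex Banach algebra of functions $g$ on $\T$ with $\|g\|_h<\infty$. Its norm dominates the supremum norm, and is invariant under translation and under $g\mapsto\bar g$. We write $[g]=\int_\T g$ and $\mathcal Tg=g(\cdot-\alpha)$. The letter $D$ denotes the derivative with respect to a parameter in $\A_h$. The denominators $q_j$ of the convergents of $\alpha$ satisfy
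\begin{equation}\label{cf}
q_{j+2}\geq2q_j,\qquad \|q_j\alpha\|_\T\leq\frac1{q_{j+1}},\qquad \|k\alpha\|_\T\geq\frac1{2q_j}\quad(0<|k|<q_j).
\end{equation}
Positive constants $C,c$ may change from line to line.

\subsection{Cocycle and rotation number}
Let $T_E(m,n)$ be the transfer matrix of $H_U$. It sends $(\phi_{n+1},\phi_n)$ to $(\phi_{m+1},\phi_m)$ when $H_U\phi=E\phi$. The transfer matrices of the background are generated by
\begin{equation*}
S_E(x)=\left[\begin{array}{cc}E-f(x)&-1\\1&0\end{array}\right],
\end{equation*}
which acts on the upper half-plane $\HH$ by $\zeta\mapsto E-f(x)-1/\zeta$. The fibered rotation number $\rho(E)\in[0,\frac12]$ of $(\alpha,S_E)$ is continuous and non-increasing. By oscillation theory, $2\rho(E)$ is the frequency of sign changes of any nonzero real solution of $H_V\phi=E\phi$. For $k\neq0$, we denote by $G_k$ the spectral gap on which $2\rho$ equals the fractional part $\{k\alpha\}$.

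\subsection{Weyl functions}\label{weyl}
For $z\in\HH$, let $M_n(z)=\phi_{n+1}/\phi_n$, where $\phi\neq0$ solves $H_U\phi=z\phi$ and is square summable at $-\infty$. Then $M_n:\HH\to\HH$ is analytic and
\begin{equation}\label{ricM}
M_n=z-U_n-1/M_{n-1}.
\end{equation}
For each $n$, the limit $M_n(E+i0)$ exists for a.e.\ $E$, and
\begin{equation}\label{sac}
\Sac^-(U)=\{E: M_n(E+i0)\in\HH\}.
\end{equation}

For the background we need a function in place of $z$. Let $v\in\A_h$ with $\min_\T\Im v>0$, and let $J_-$ and $J_+$ be the restrictions to $(-\infty,0]$ and $[1,\infty)$ of the operator with potential $(f-v)(x+n\alpha)$. Their imaginary parts are negative and bounded away from zero, so they are invertible. Define
\begin{equation*}
a(x;v)=-1/J_-^{-1}(0,0),\qquad b(x;v)=-J_+^{-1}(1,1).
\end{equation*}
These functions are continuous in $x$ and analytic in $v$. We have $\Im a>0>\Im b$, and both solve
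\begin{equation}\label{ric}
m(x)=v(x)-f(x)-1/m(x-\alpha).
\end{equation}
By \eqref{ric}, $a$ and $\bar b$ stay in a compact subset of $\HH$ when $v$ is bounded and $\Im v$ is bounded away from zero.

\subsection{Hyperbolic distance}
For $M,a\in\HH$, put
\begin{equation*}
\delta(M,a)=\frac{|M-a|}{2\sqrt{\Im M\,\Im a}},\qquad \Psi(M,a)=\ln\left(1+\delta(M,a)^2\right)=\ln\frac{|M-\bar a|^2}{4\,\Im M\,\Im a}.
\end{equation*}
Both are increasing functions of the hyperbolic distance. If $a$ stays in a compact subset of $\HH$ and $\delta(M,a)$ stays bounded, then $M$ stays in a compact subset of $\HH$ and $|M-a|\leq C\delta(M,a)$.

\begin{lem}\label{hypl}
Let $\K\subset\HH$ be compact, $a,a'\in\K$ and $M\in\HH$. Let $F(\zeta)=\omega-1/\zeta$, where $\Im\omega\geq t$ and $0<t\leq1$. With constants depending only on $\K$,
\begin{align}
\delta(F(M),F(a))&\leq(1-ct)\,\delta(M,a),\label{h1}\\
\Psi(F(M),F(a))&\leq\Psi(M,a)-ct\left|\frac{M-a}{M-\bar a}\right|^2,\label{h2}\\
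\delta(M,a')&\leq\delta(M,a)+C|a-a'|\,(1+\delta(M,a)),\label{h3}\\
\Psi(M,a)&\leq\Psi(M,a')+2\Re\frac{\overline{(a-a')}\,(M-a)}{(a-\bar a)(M-\bar a)}+C|a-a'|^2.\label{h4}
\end{align}
\end{lem}

\begin{proof}
The map $\zeta\mapsto\Re\omega-1/\zeta$ preserves $\delta$. Adding $i\Im\omega$ to both points keeps their difference, increases the first imaginary part, and multiplies the second by at least $1+ct$. This gives \eqref{h1}. Since $\delta^2/(1+\delta^2)=|M-a|^2/|M-\bar a|^2$, \eqref{h2} follows from \eqref{h1} and $\ln(1-x)\leq-x$.

For \eqref{h3}, use $|M-a'|\leq|M-a|+|a-a'|$, $\sqrt{\Im a/\Im a'}\leq1+C|a-a'|$, and
\begin{equation*}
\frac1{2\sqrt{\Im M\,\Im a}}=\frac{\sqrt{1+\delta(M,a)^2}}{|M-\bar a|}\leq\frac{1+\delta(M,a)}{\Im a}.
\end{equation*}
Finally,
\begin{equation*}
\partial_{\bar a}\Psi=\frac1{a-\bar a}-\frac1{M-\bar a}=\frac{M-a}{(a-\bar a)(M-\bar a)}.
\end{equation*}
As $|M-\bar a|\geq\Im a$, the second derivatives of $\Psi(M,\cdot)$ are bounded on the convex hull of $\K$, uniformly in $M$. So \eqref{h4} is Taylor's formula.
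\end{proof}

\section{The construction of almost invariant sections}

We begin with the normal form at a typical energy.

\begin{lem}[Theorem 1.2 and Lemma 1.5, \cite{AFK}]\label{afk}
Let $f$ be real analytic and $\alpha$ irrational.
\begin{enumerate}
\item[(i)] For a.e.\ $E\in Z$, there is an analytic $B:\T\to{\rm SL}(2,\R)$ such that $B(x+\alpha)S_E(x)B(x)^{-1}\in{\rm SO}(2,\R)$ for all $x$.
\item[(ii)] If $\mathcal P\subset[0,1)$ has full measure, then $\rho(E)\in\mathcal P$ for a.e.\ $E\in Z$.
\end{enumerate}
\end{lem}

Let $Z_0$ be the set of $E\in Z$ for which such a $B$ exists and
\begin{equation}\label{dio}
\|2q_j\rho(E)\|_\T\geq j^{-2}\quad\text{for all large }j .
\end{equation}
By the Borel--Cantelli lemma and Lemma \ref{afk}, $Z\setminus Z_0$ is a null set.

Fix $E\in Z_0$. Rotations fix $i$, so $a_*(x)=B(x+\alpha)^{-1}\cdot i$ is a real analytic map $\T\to\HH$ which solves \eqref{ric} with $v=E$. Write $a_*=e^{\varphi_*}$ with $0<\Im\varphi_*<\pi$. Then
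\begin{equation}\label{mean}
[\varphi_*]=2\pi i\rho(E).
\end{equation}
Indeed, $\Im a_*=\mathcal T(|a_*|^{-2}\Im a_*)$ by \eqref{ric}, so $[\ln|a_*|]=0$. Moreover, $\phi_n=\prod_{l=0}^{n-1}a_*(\theta+l\alpha)$ solves the eigenvalue equation for $n\geq1$, and $\Re\phi_n$ changes sign with frequency $[\Im\varphi_*]/\pi$.

The goal of this section is to continue $a_*$ to nearby complex parameters, up to a very small error.

\begin{thm}\label{kam}
Let $E\in Z_0$, $h>0$ and $0<\kappa'<1$. There are $C,\sigma_0>0$ with the following property. For each $0<\sigma<\sigma_0$, there is an analytic map $u\mapsto\widetilde a(\cdot;u)\in C(\T)$ on the ball $\{u\in\A_h:\|u\|_h<\sigma\}$ such that
\begin{gather}
\widetilde a(\cdot;0)=a_*,\qquad \|D\widetilde a\|+\|D^2\widetilde a\|\leq C,\label{k1}\\
\max_{x\in\T}\left|\widetilde a(x;u)+\frac1{\widetilde a(x-\alpha;u)}+f(x)-E-u(x)\right|\leq\exp(-\sigma^{-\kappa'}).\label{k2}
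\end{gather}
\end{thm}

Choose $0<h_0\leq h/2$ with $f,\varphi_*\in\A_{2h_0}$, and put
\begin{equation*}
h_j=h_0\left(1+\frac1j\right),\quad h_j'=\frac{h_j+h_{j+1}}2,\quad K_j=\frac{q_{j+1}}{j^3},\quad \varepsilon_j=\exp\left(-\frac{q_j}{j^6}\right).
\end{equation*}
Let $\Pi_j$ be the projection on the Fourier modes $|k|\leq K_j$. The next lemma solves the truncated homological equation. It is proved in the Appendix.

\begin{lem}\label{lin}
Given $A>0$, the following holds for all large $j$. Suppose
\begin{equation*}
\|\psi\|_{h_j}\leq A,\qquad |\Re[\psi]|\leq 1/q_j,\qquad |e^{q_j[\psi]}-1|\geq j^{-2}.
\end{equation*}
Then there is a linear operator $\mathcal G$ on $\A_{h_j'}$, depending analytically on $\psi$, with
\begin{equation*}
\Pi_j(I-e^{\psi}\mathcal T)\mathcal G=\Pi_j,\qquad \|\mathcal G\|\leq\varepsilon_j^{-1/4}.
\end{equation*}
\end{lem}

\begin{proof}[\bf Proof of Theorem \ref{kam}]
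Let
\begin{equation*}
\mathcal R(\varphi,u)=e^{\varphi}+e^{-\mathcal T\varphi}+f-E-u,
\end{equation*}
so that $\mathcal R(\varphi_*,u)=-u$. Since $q_j$ grows at least geometrically, $\sum_j(j^3q_j)^2\varepsilon_j^{1/2}<\infty$. Take $j_0$ large, in particular so that $\sum_{j\geq j_0}j^3q_j\varepsilon_j^{1/2}\leq1$, and put
\begin{equation*}
r_j=\frac{\varepsilon_{j_0}}{j^3q_j}.
\end{equation*}
For $j\geq j_0$ we construct analytic maps $\xi_j$ from $\{\|u\|_h<r_j\}$ to $\A_{h_j'}$. With $\varphi_j=\varphi_*+\sum_{j_0\leq i<j}\xi_i$, they will satisfy
\begin{equation}\label{ind}
\xi_j(0)=0,\qquad \|\xi_j(u)\|_{h_j'}\leq\varepsilon_j^{1/2},\qquad \|\mathcal R(\varphi_{j+1}(u),u)\|_{h_{j+1}}\leq\varepsilon_{j+1}.
\end{equation}
The constants in the inductive step do not depend on $j_0$.

Suppose the $\xi_i$ with $j_0\leq i<j$ are known, and let $\|u\|_h<r_j$. Then $\|\mathcal R(\varphi_j,u)\|_{h_j}\leq\varepsilon_j$; for $j=j_0$ this holds because $r_{j_0}\leq\varepsilon_{j_0}$. By the Schwarz lemma,
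\begin{equation}\label{close}
\|\varphi_j(u)-\varphi_*\|_{h_j}\leq\sum_{j_0\leq i<j}\varepsilon_i^{1/2}\,\frac{r_j}{r_i}\leq\frac1{j^3q_j}.
\end{equation}
Let $\psi=-\varphi_j-\mathcal T\varphi_j$. By \eqref{mean} and \eqref{close}, $|q_j[\psi]+4\pi iq_j\rho(E)|\leq2j^{-3}$. In view of \eqref{dio}, Lemma \ref{lin} applies with $A=2\|\varphi_*\|_{2h_0}+2$.

A direct computation gives
\begin{equation}\label{split}
e^{-\varphi_j}\mathcal R(\varphi_j+\xi,u)=(I-e^\psi\mathcal T)\xi+\mathcal N(\xi),
\end{equation}
where
\begin{equation*}
\mathcal N(\xi)=e^{-\varphi_j}\mathcal R(\varphi_j,u)+(e^\xi-1-\xi)+e^\psi\,\mathcal T(e^{-\xi}-1+\xi).
\end{equation*}
On the ball $\|\xi\|_{h_j'}\leq\varepsilon_j^{1/2}$, the map $\mathcal N$ is bounded by $C\varepsilon_j$ and has Lipschitz constant $C\varepsilon_j^{1/2}$. So $\xi\mapsto-\mathcal G\mathcal N(\xi)$ is a contraction of this ball. Let $\xi_j(u)$ be its fixed point. It is analytic in $u$, being a uniform limit of analytic iterates. It vanishes at $u=0$, because there $\varphi_j=\varphi_*$ and $\mathcal N(0)=0$.

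For $\xi=\xi_j$, the function \eqref{split} has norm at most $C\varepsilon_j^{1/2}$ in $\A_{h_j'}$. By Lemma \ref{lin}, it is annihilated by $\Pi_j$. Hence
\begin{equation*}
\|\mathcal R(\varphi_{j+1},u)\|_{h_{j+1}}\leq C\varepsilon_j^{1/2}e^{-(h_j'-h_{j+1})K_j}\leq\exp\left(-c\,\frac{q_{j+1}}{j^5}\right)\leq\varepsilon_{j+1}.
\end{equation*}
This proves \eqref{ind}.

Given a small $\sigma$, choose $j$ with $r_{j+1}<2\sigma\leq r_j$ and let $\widetilde a=e^{\varphi_{j+1}}$. For $\|u\|_h<\sigma$ and $i\leq j$, Cauchy's estimates bound the first two derivatives of $\xi_i$ by $C\varepsilon_i^{1/2}r_i^{-2}$. This is summable in $i$, so \eqref{k1} holds with $C$ independent of $\sigma$. If $\sigma$ is small, then $j$ is large and
\begin{equation*}
\sigma^{-\kappa'}\leq\left(\frac{2(j+1)^3q_{j+1}}{\varepsilon_{j_0}}\right)^{\kappa'}\leq\frac{q_{j+1}}{(j+1)^6}.
\end{equation*}
Thus \eqref{k2} follows from \eqref{ind}.
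\end{proof}

\section{Perturbation near a typical energy}

Fix $h>0$ and $0<\kappa<1$. Let $\chi(r)=\exp(-r^{-\kappa})$ and $\chi(0)=0$. This function is increasing, and near $0$ it is convex and satisfies $\chi(r)\leq r$. So for small $r>0$ the set
\begin{equation*}
\Omega_r=\left\{u+it:\ u\in\A_h\text{ real valued},\ \|u\|_h\leq r,\ 0<t\leq r,\ t\geq\chi(\|u\|_h/2)\right\}
\end{equation*}
is convex. Here $t$ is a number. We first show that $a$ and $b$ are almost complex conjugate on $E+\Omega_r$.

\begin{thm}\label{tang}
Let $E\in Z_0$. There are $r,C>0$ and a compact set $\K\subset\HH$ such that for all $x\in\T$ and $u+it\in\Omega_r$, the following hold at $(x;E+u+it)$:
\begin{gather}
a,\bar b\in\K,\qquad \|Da\|+\|Db\|\leq C,\label{t1}\\
|b-\bar a|\leq Ct,\qquad |Db\cdot g-\overline{Da\cdot g}|\leq Ct\|g\|_h\quad\text{for real valued }g\in\A_h.\label{t2}
\end{gather}
\end{thm}

\begin{proof}
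Fix $\kappa'\in(\kappa,1)$ and apply Theorem \ref{kam} with $\sigma=2(\|u\|_h+t)$. Either $t\geq\sigma/4$ or $\|u\|_h\geq\sigma/4$, and in both cases $t\geq\chi(\sigma/8)$. So for small $r$, the error in \eqref{k2} is at most $t^3$. By \eqref{k1}, $\widetilde a$ is within $C\sigma$ of $a_*$, and takes values in a fixed compact subset of $\HH$.

Let $\|u'-u-it\|_h\leq t/2$. Then $\|u'\|_h<\sigma$ and $\Im u'\geq t/2$ on $\T$. The number
\begin{equation*}
\Delta=\max_{x\in\T}\delta\left(a(x;E+u'),\widetilde a(x;u')\right)
\end{equation*}
is finite by continuity. The map $\zeta\mapsto E+u'(x)-f(x)-1/\zeta$ sends $a(x-\alpha)$ to $a(x)$, and sends $\widetilde a(x-\alpha)$ to within $t^3$ of $\widetilde a(x)$. By \eqref{h1} and \eqref{h3},
\begin{equation*}
\Delta\leq(1-ct)\Delta+Ct^3(1+\Delta).
\end{equation*}
For small $r$ this gives $\Delta\leq Ct^2$, and so $|a(x;E+u')-\widetilde a(x;u')|\leq Ct^2$.

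The function $\widetilde b(x;u')=\overline{\widetilde a(x;\overline{u'})}$ is analytic in $u'$ and also satisfies \eqref{k2}. The same map sends $1/b(x)$ to $1/b(x-\alpha)$, and sends $1/\widetilde b(x)$ to within $t^3$ of $1/\widetilde b(x-\alpha)$. All these points lie in $\HH$. Applying the argument to $1/b$ and $1/\widetilde b$, we get $|b(x;E+u')-\widetilde b(x;u')|\leq Ct^2$.

By Cauchy's estimate, at $u'=u+it$ we have
\begin{equation*}
\|Da-D\widetilde a\|+\|Db-D\widetilde b\|\leq Ct .
\end{equation*}
It remains to check \eqref{t1} and \eqref{t2} for $\widetilde a$ and $\widetilde b$. For real valued $g$, the conjugates of $\widetilde b$ and $D\widetilde b\cdot g$ at $u+it$ are the values of $\widetilde a$ and $D\widetilde a\cdot g$ at $u-it$. So both claims follow from \eqref{k1}.
\end{proof}

\begin{rem}
Theorem \ref{tang} contains a local form of the gap estimate of \cite{LS}, valid for all frequencies. Let $I\subset(E-\sigma,E+\sigma)$ be an interval which misses the spectrum of $H_V$. At height $t=\chi(\sigma/2)$ above its center, the imaginary part of the diagonal Green function $1/(b-a)$ is at least $c$ and at most $4t/|I|^2$. Since $\kappa<1$ is arbitrary, $|I|\leq\exp(-\sigma^{-\kappa})$ for small $\sigma$.
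\end{rem}

We now turn to $U=V+W$ as in Theorem \ref{main}. Let $x_n=\theta+n\alpha$ and
\begin{equation*}
\eta_n=\chi(\|g_n\|_h),\qquad e_n=|w_n|+\|g_n-g_{n-1}\|_h+\eta_n+\eta_{n-1}.
\end{equation*}
By \eqref{hyp}, $\eta\in\ell^1$, $e\in\ell^2$ and $\|g_n\|_h\to0$. For $z\in\HH$, put
\begin{equation*}
v_n=z-g_n+i\eta_n,\qquad a_n=a(x_n;v_n),\qquad b_n=b(x_n;v_n).
\end{equation*}
The summable shift $i\eta_n$ will keep $v_n$ in the region of Theorem \ref{tang}.

Let $F_n(\zeta)=z-U_n-1/\zeta$, so that $M_n=F_n(M_{n-1})$ by \eqref{ricM}. The sequences $a_n$ and $b_n$ solve this recursion up to the errors
\begin{equation}\label{res}
\begin{split}
p_n&:=a_n-F_n(a_{n-1})=w_n+i\eta_n+\frac1{a(x_{n-1};v_{n-1})}-\frac1{a(x_{n-1};v_n)},\\
p_n'&:=b_n-F_n(b_{n-1})=w_n+i\eta_n+\frac1{b(x_{n-1};v_{n-1})}-\frac1{b(x_{n-1};v_n)},
\end{split}
\end{equation}
where we used \eqref{ric}. For $N\geq1$, define
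\begin{equation*}
\Phi_N(z)=\sum_{n\leq-N}p_n'X_n,\qquad X_n=\frac{M_n-a_n}{(a_n-b_n)(M_n-b_n)}.
\end{equation*}
This definition does not involve a choice of real energy $E$.

\begin{lem}\label{conv}
The function $\Phi_N$ is analytic on $\HH$, and $\sum_n\delta(M_n,a_n)^2<\infty$ for each $z\in\HH$.
\end{lem}

\begin{proof}
Let $z$ range over a compact subset of $\HH$, on which the constants will depend. By Section \ref{weyl}, the points $M_n$, $a_n$, $\bar b_n$ and $F_n(a_{n-1})$ stay in a compact subset of $\HH$. By Cauchy's estimate, $1/a$ and $1/b$ are uniformly Lipschitz on the segments from $v_{n-1}$ to $v_n$. Hence $|p_n|+|p_n'|\leq Ce_n$.

By \eqref{h1} and \eqref{h3}, the bounded sequence $\delta_n=\delta(M_n,a_n)$ satisfies $\delta_n\leq(1-c)\delta_{n-1}+Ce_n$. Therefore
\begin{equation*}
|X_n|\leq C\delta_n\leq C\sum_{l\geq0}(1-c)^le_{n-l}.
\end{equation*}
The right side is an $\ell^2$ sequence independent of $z$. So the series for $\Phi_N$, whose terms are analytic, converges uniformly.
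\end{proof}

The main estimate of this section is uniform up to the real axis.

\begin{thm}\label{key}
For every $E\in Z_0$ there are $N\geq1$ and $y_0,C>0$ such that
\begin{equation}\label{keye}
0\leq\Psi(M_{-N}(z),a_{-N}(z))\leq2\Re\Phi_N(z)+C
\end{equation}
for all $z\in\HH$ with $|\Re z-E|\leq\Im z\leq y_0$. For these $z$, $a_{-N}(z)$ stays in a compact subset of $\HH$.
\end{thm}

\begin{proof}
Take a small $r$ as in Theorem \ref{tang} and let $y_0=r/2$. Choose $N$ so that $\|g_n\|_h\leq r/2$ for $n\leq-N$. Below, $n\leq-N$ and $y=\Im z$, and the constants do not depend on $n$ or $z$.

We have $v_n-E=u+it$ with $\|u\|_h\leq y+\|g_n\|_h$ and $t=y+\eta_n$. Since
\begin{equation*}
\chi(\|u\|_h/2)\leq\max\{\chi(y),\chi(\|g_n\|_h)\}\leq t,
\end{equation*}
the point $v_n$ lies in $E+\Omega_r$. By convexity, so does the segment from $v_{n-1}$ to $v_n$. In particular $a_n$, $\bar b_n$ and $F_n(a_{n-1})$ stay in a fixed compact subset of $\HH$.

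On this segment, the imaginary part is at most $y+\eta_n+\eta_{n-1}$. We integrate the derivatives of $1/a$ and $1/b$ along it, and split
\begin{equation*}
v_n-v_{n-1}=-(g_n-g_{n-1})+i(\eta_n-\eta_{n-1}).
\end{equation*}
The bound \eqref{t1} applies to both terms, and \eqref{t2} applies to the first. By \eqref{res},
\begin{equation}\label{e1}
|p_n|+|p_n'|\leq Ce_n,\qquad |p_n'-\bar p_n|\leq C(ye_n+\eta_n+\eta_{n-1}).
\end{equation}

Let
\begin{equation*}
\nu_n=\left|\frac{M_n-a_n}{M_n-\bar a_n}\right|<1,\qquad X_n^0=\frac{M_n-a_n}{(a_n-\bar a_n)(M_n-\bar a_n)}.
\end{equation*}
Since $|M_n-b_n|\geq|\Im b_n|\geq c$ and $|a_n-b_n|\geq c$, \eqref{t2} gives
\begin{equation}\label{e2}
|X_n^0|\leq C\nu_n,\qquad |X_n-X_n^0|\leq C|b_n-\bar a_n|\,\nu_n\leq C(y+\eta_n)\nu_n .
\end{equation}

Write $\Psi_n=\Psi(M_n,a_n)$. Apply \eqref{h4} with $a=a_n$ and $a'=F_n(a_{n-1})$, and then \eqref{h2} with $F=F_n$. This yields
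\begin{equation*}
\Psi_n-\Psi_{n-1}\leq-cy\nu_{n-1}^2+2\Re(\bar p_nX_n^0)+Ce_n^2 .
\end{equation*}
By \eqref{e1} and \eqref{e2}, replacing $\bar p_nX_n^0$ by the analytic term $p_n'X_n$ costs at most $C(ye_n\nu_n+\eta_n+\eta_{n-1})$. Moreover $Cye_n\nu_n\leq cy\nu_n^2+C'e_n^2$, with the same $c$ as in the last display. Therefore
\begin{equation*}
\Psi_n-\Psi_{n-1}\leq cy(\nu_n^2-\nu_{n-1}^2)+2\Re(p_n'X_n)+C(e_n^2+\eta_n+\eta_{n-1}).
\end{equation*}
By Lemma \ref{conv}, $\Psi_n\to0$ and $\nu_n\to0$ as $n\to-\infty$. Summing over $n\leq-N$ proves \eqref{keye}.
\end{proof}

\section{Proof of the main theorems}

We use two known results. The first is Plessner's theorem.

\begin{lem}[Chapter 6, \cite{Pom}]\label{ples}
Let $\Phi$ be analytic on $\HH$. For a.e.\ $E\in\R$, either $\Phi$ has a finite nontangential limit at $E$, or the image under $\Phi$ of every truncated Stolz angle with vertex $E$ is dense in $\mathbb C$.
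\end{lem}

\begin{lem}[Theorems 1.4, 3.10 and 4.2, \cite{LaS}]\label{las}
Let $U$ and $U'$ be bounded real sequences, and let $T_E$ be the transfer matrix of $H_U$.
\begin{enumerate}
\item[(i)] If $U_{n+n_j}\to U'_n$ for every $n>0$ along some sequence $n_j\to\infty$, then $\Sac^+(U)\subset\Sac^+(U')$.
\item[(ii)] For a.e.\ $E\in\Sac^+(U)$, $\|T_E(n,0)\|\leq C_En$ for all $n\geq1$.
\item[(iii)] If $U=U'$ on $[m-l,m+l]$ and $H_{U'}$ has no spectrum in $(E-\gamma,E+\gamma)$, then $\|T_E(m+l,m-l)\|\geq\frac12\gamma^2(1+\gamma^2)^{l-1}$.
\end{enumerate}
\end{lem}

\begin{proof}[\bf Proof of Theorem \ref{main}]
The reflection $n\mapsto-n$ exchanges the two half-lines and replaces $\alpha$ by $-\alpha$. It preserves the hypotheses and the set $Z$. So it suffices to prove $Z\subset\Sac^-(V+W)$ and $\Sac^+(V+W)\subset Z$. The statement about $V$ is then the case $W=0$.

Let $E\in Z_0$ be such that, for every $N$, the alternative of Lemma \ref{ples} holds for $\Phi_N$ and the limit $M_{-N}(E+i0)$ exists. This excludes only a null subset of $Z$. Take $N$ from Theorem \ref{key}. By \eqref{keye}, $\Re\Phi_N$ is bounded below on a truncated Stolz angle at $E$, so the image of that angle is not dense. Hence $\Phi_N(E+iy)$ has a finite limit as $y\to0$.

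Using \eqref{keye} again, we see that $\Psi(M_{-N},a_{-N})$ stays bounded along $E+iy$. So $M_{-N}(E+iy)$ stays in a compact subset of $\HH$, and $M_{-N}(E+i0)\in\HH$. By \eqref{sac}, this proves the first inclusion.

For the second, note that $W_n\to0$. So every sequence $f(\theta'+n\alpha)$ is a limit of shifts of $V+W$ as in Lemma \ref{las}(i). By the Ishii--Pastur theorem (see \cite[Section 3]{LaS}), for a.e.\ $\theta'$ the set $\Sac^+$ of this sequence is contained in $Z$. Hence $\Sac^+(V+W)\subset Z$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main1}]
In case (i), take $g_n=0$. In the other cases, take $w=0$ and let $g_n$ be the constant $W_n$. In case (ii), $\chi(|W_n|)\leq C|W_n|^p$. In case (iii), choose $1/s<\kappa<1$. Then $\chi(|W_n|)\leq\exp(-c(\ln|n|)^{s\kappa})$ for large $|n|$, which is summable. So \eqref{hyp} holds in all cases.
\end{proof}

Theorem \ref{main2} requires two more lemmas. They say that the gaps of AMO are not too small, and that they come close to a typical energy.

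\begin{lem}[Theorem 1.1, \cite{LYZZ}]\label{low}
For the AMO with $0<\lambda<1$ and Diophantine $\alpha$, there are $c,C>0$ such that $|G_k|\geq ce^{-C|k|}$ for all $k\neq0$.
\end{lem}

The second is a one-sided form of a theorem of Kim \cite{Kim}. We include its short proof.

\begin{lem}\label{target}
For a.e.\ $\tau\in(0,1)$ and each choice of sign, there is a sequence of integers $k\to+\infty$ along which $0<\pm(\{k\alpha\}-\tau)=o(1/k)$.
\end{lem}

\begin{proof}
We treat the plus sign; the other is symmetric. For $0<\epsilon<1$, let
\begin{equation*}
A_j=\bigcup_{q_j<k\leq2q_j}\left(k\alpha-\frac{\epsilon}{2q_j},\,k\alpha\right)\subset\T .
\end{equation*}
These arcs are disjoint by \eqref{cf}. By equidistribution, $|A_j\cap I|\to\frac\epsilon2|I|$ for every arc $I$. So $\limsup A_j$ has measure at least $\frac\epsilon2|I|$ in every $I$, and it has full measure by the Lebesgue density theorem. For $\tau\in(0,1)$ in this set, $0<\{k\alpha\}-\tau<\epsilon/k$ for infinitely many $k$. Now let $\epsilon\to0$ along a sequence.
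\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main2}]
For $0<\lambda<1$ we have $Z=\Sigma_{\lambda,\alpha}$ by \cite{BJ}. So the case $s>1$ follows from Theorems \ref{main} and \ref{main1}.

Let $s\leq1$. By reflection, it suffices to show that $\Sac^+(V+W)$ is a null set. It is contained in $Z$, since that part of the proof of Theorem \ref{main} used only $W_n\to0$.

The monotone function $\rho$ is differentiable a.e., and it maps the set $\{\rho'=0\}$ to a null set. By Lemma \ref{afk}(ii), for a.e.\ $E\in Z$ we have $\rho'(E)<0$, and $\tau=2\rho(E)$ satisfies the conclusion of Lemma \ref{target}. We show that the bound of Lemma \ref{las}(ii) fails at every such $E$.

Let $k\to\infty$ along the sequence of Lemma \ref{target}, with the sign of $\mu$. Write the center of $G_k$ as $E-d_k$. Since $\rho$ is non-increasing and $\rho'(E)<0$, we have $d_k/\mu>0$ and $d_k=o(1/k)$. Put
\begin{equation*}
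m=\left\lfloor\exp\left((\mu/d_k)^{1/s}\right)\right\rfloor,\qquad l=\lfloor\sqrt m\rfloor,\qquad \gamma=|G_k|/4 .
\end{equation*}
As $s\leq1$, we have $k=o(\ln m)$. By Lemma \ref{low}, $\gamma\geq m^{-1/10}$ for large $k$.

The function $t\mapsto\mu(\ln t)^{-s}$ takes the value $d_k$ at a point of $[m,m+1)$, and its derivative is $O(1/t)$. Hence
\begin{equation*}
|W_n-d_k|\leq Cm^{-1/2}\leq\gamma\qquad\text{for }|n-m|\leq l .
\end{equation*}
Let $U'=V+W$ on $[m-l,m+l]$ and $U'=V+d_k$ elsewhere. The operator $H_V+d_k$ has no spectrum in $(E-2\gamma,E+2\gamma)$, so $H_{U'}$ has none in $(E-\gamma,E+\gamma)$. By Lemma \ref{las}(iii), for large $k$,
\begin{equation*}
\|T_E(m+l,0)\|\,\|T_E(m-l,0)\|\geq\|T_E(m+l,m-l)\|\geq\tfrac12\gamma^2(1+\gamma^2)^{l-1}\geq e^{m^{1/4}}.
\end{equation*}
Thus $\|T_E(n,0)\|$ is not $O(n)$, and the proof is complete.
\end{proof}

\section*{Appendix}

\begin{proof}[\bf Proof of Lemma \ref{lin}]
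Write $q=q_j$, $\Pi=\Pi_j$ and $d=h_j-h_j'\geq cj^{-2}$. All norms are taken in $\A_{h_j'}$. The operator $\mathcal U=e^\psi\mathcal T$ has powers
\begin{equation*}
\mathcal U^l=e^{\psi^{(l)}}\mathcal T^l,\qquad \psi^{(l)}=\psi+\mathcal T\psi+\dots+\mathcal T^{l-1}\psi .
\end{equation*}
Comparing Fourier coefficients, we get
\begin{equation*}
\|\psi^{(l)}-l[\psi]\|\leq A\sup_{k\neq0}e^{-d|k|}P_l(k),\qquad P_l(k)=\frac{|\sin\pi lk\alpha|}{|\sin\pi k\alpha|}.
\end{equation*}

Let $Q=q_{\lfloor j/2\rfloor}$. By \eqref{cf}, $c2^{j/4}\leq Q\leq C2^{-j/4}q$. For $0\leq l\leq q$, \eqref{cf} also gives
\begin{align*}
P_l(k)&\leq Q,& P_q(k)&\leq\pi|k|Q/q&&\text{if }0<|k|<Q,\\
P_l(k)&\leq q,& P_q(k)&\leq\pi|k|&&\text{if }|k|\geq Q.
\end{align*}
For the last bound, use \eqref{cf} when $|k|<q$, and $P_q(k)\leq q$ otherwise. Now $\sup_k|k|e^{-d|k|}\leq Cj^2$, and $\sup_{|k|\geq Q}|k|e^{-d|k|}\leq C2^{-j}$. Therefore
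\begin{equation*}
\|\psi^{(l)}-l[\psi]\|\leq C2^{-j/5}q\quad(0\leq l\leq q),\qquad \|\psi^{(q)}-q[\psi]\|\leq C2^{-j/5}.
\end{equation*}

By the first estimate and $|\Re[\psi]|\leq1/q$, the operator $\mathcal S=I+\mathcal U+\dots+\mathcal U^{q-1}$ satisfies
\begin{equation*}
\|\mathcal S\|\leq q\exp\left(1+C2^{-j/5}q\right).
\end{equation*}
Let $\vartheta=e^{q[\psi]}$, so that $|\vartheta|\leq e$. We have $\|(\mathcal T^q-I)\Pi\|\leq2\pi K_j\|q\alpha\|_\T\leq2\pi j^{-3}$. Together with the second estimate, this yields
\begin{equation*}
\|(\mathcal U^q-\vartheta)\Pi\|\leq Cj^{-3}.
\end{equation*}
Since $|1-\vartheta|\geq j^{-2}$, for large $j$ the operator $\mathcal L=\Pi(I-\mathcal U^q)\Pi$ is invertible on the range of $\Pi$, and $\|\mathcal L^{-1}\|\leq2j^2$.

Define $\mathcal G=\mathcal S\mathcal L^{-1}\Pi$. This formula is analytic in $\psi$. From $(I-\mathcal U)\mathcal S=I-\mathcal U^q$ we get $\Pi(I-\mathcal U)\mathcal G=\Pi$. Finally, $q\geq c2^{j/2}$, so for large $j$,
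\begin{equation*}
\|\mathcal G\|\leq2j^2q\exp\left(1+C2^{-j/5}q\right)\leq\exp\left(\frac{q}{4j^6}\right)=\varepsilon_j^{-1/4}.\qedhere
\end{equation*}
\end{proof}

\end{document}
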